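# Sharp resonance counts for generic analytic Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every small analytic perturbation of any real-analytic Anosov diffeomorphism of a closed $d$-manifold has $\asymp|\log r|^d$ resonances of modulus at least $r$. We also extend the explicit spectra of Pollicott and Sewell to tori of every dimension.

## 1. Introduction

Let $M$ be a closed connected real-analytic manifold of dimension $d$. For a smooth Anosov diffeomorphism $G$ of $M$, the determinant
$$d_G(z)=\exp\Big(-\sum_{m\ge1}\frac{z^m}{m}\sum_{G^mx=x}\frac1{|\det(I-D_xG^m)|}\Big)$$
extends to an entire function. Its zeros are the inverses of the nonzero resonances of $f\mapsto f\circ G$, with multiplicity (Kitaev, Liverani–Tsujii, Baladi–Tsujii; see [J1, Theorem 2]). Let $N_G(r)$ be the number of resonances of modulus at least $r$.

### Previous results

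A hyperbolic toral automorphism has only one nonzero resonance, namely $1$. Adam [A] showed that generic perturbations on $\mathbb T^2$ have another. Slipantschuk, Bandtlow and Just [SBJ1] found Anosov maps of $\mathbb T^2$ with infinite, explicit spectra. Pollicott and Sewell [PS] simplified the proof and treated two further families, for which $N_G(r)\asymp|\log r|^2$. The strongest later results are the following.

* Slipantschuk, Bandtlow and Just [SBJ2] constructed explicit maps with $N_G(r)\sim c|\log r|^2$ in every homotopy class of Anosov maps of $\mathbb T^2$. They note that this behaviour is believed to be generic.
* Jézéquel [J1, Theorems 3 and 4] proved that every real-analytic Anosov $G$ satisfies
$$N_G(r)=O(|\log r|^d),\qquad \log|d_G(z)|\le C+C\log^{d+1}(1+|z|).\tag{1}$$
* Adapting [BN], he also proved a dichotomy [J1, Theorem 5]. In each connected component of the space of analytic Anosov diffeomorphisms, the property
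$$\limsup_{r\to0}\frac{\log N_G(r)}{\log|\log r|}=d\tag{2}$$
holds either nowhere or on a dense set. Using [SBJ2], he deduced density on $\mathbb T^2$.

See [J2] for a recent account. For $d\ge3$ we know of no earlier case of (2), apart from what follows by taking products of two-dimensional examples.

### New results

Fix an analytic Riemannian metric. Let $(E_k)_{k\ge1}$ be an orthonormal basis of real vector fields with $\nabla^*\nabla E_k=\kappa_k^2E_k$ and $0\le\kappa_1\le\kappa_2\le\cdots$. Let the $\omega_k$ be independent and uniform on $[-1,1]$. Given a diffeomorphism $F$, put
$$G_X(x)=F(\exp_xX(x)),\qquad X_\omega=\varepsilon\sum_k\omega_ke^{-\sigma\kappa_k}E_k .$$
On a flat torus, $X_\omega$ is a random Fourier series.

**Theorem A.** *Let $F$ be any real-analytic Anosov diffeomorphism of $M$, and let $\sigma>0$. For all sufficiently small $\varepsilon>0$, the map $G=G_{X_\omega}$ is a real-analytic Anosov diffeomorphism, and almost surely*
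$$0<\liminf_{r\to0}\frac{N_G(r)}{|\log r|^d}\le\limsup_{r\to0}\frac{N_G(r)}{|\log r|^d}<\infty.\tag{3}$$
*In particular, $F$ is a limit of maps satisfying (3), uniformly on a complex neighbourhood of $M$.*

Thus the first alternative in Jézéquel's dichotomy never occurs, on any manifold. Transitivity is not assumed. The theorem is new even on $\mathbb T^2$, since (3) gives the exact order of growth for all small $r$, whereas (2) gives the exponent along a subsequence.

**Corollary.** *A $C^\infty$-generic Anosov diffeomorphism of $M$ has infinitely many resonances, and the limsup in (2) is at least $d$.*

Our second theorem generalises the formulas of [PS]. Write $\mathbb T^d=\{z\in\mathbb C^d:|z_i|=1\}$, $e_k(z)=z^k$, and $b_\lambda(\zeta)=(\zeta+\lambda)/(1+\bar\lambda\zeta)$ for $|\lambda|<1$. Let $Q$ be a nondegenerate symmetric integer matrix, and put $\langle k,l\rangle=k^{\mathsf T}Ql$. For $\ell\in\mathbb Z^d$ with $\langle\ell,\ell\rangle=0$, define the shear $S_{\ell,\lambda}$ by
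$$e_k\circ S_{\ell,\lambda}=e_k\cdot b_\lambda(e_\ell)^{\langle k,\ell\rangle}\qquad(k\in\mathbb Z^d).$$
Let $P\in GL_d(\mathbb Z)$ have finite order and preserve $\langle\cdot,\cdot\rangle$, and define $\hat P$ by $e_k\circ\hat P=e_{Pk}$. Put $\lambda^{[n]}=\lambda^n$ for $n\ge0$ (with $0^0=1$), and $\lambda^{[n]}=\bar\lambda^{-n}$ for $n<0$.

**Theorem B.** *Let $T=S_{\ell_1,\lambda_1}\circ\dots\circ S_{\ell_m,\lambda_m}\circ\hat P$, and suppose that the vectors $P^i\ell_j$ span $\mathbb R^d$. Then $T$ is a volume-preserving Anosov diffeomorphism whose unstable dimension is the positive index of $Q$. Moreover,*
$$d_T(z)=\prod_O\Big(1-z^{\#O}\prod_{k\in O}\Lambda(k)\Big),\qquad \Lambda(k)=\prod_j\lambda_j^{[\langle k,\ell_j\rangle]},$$
*where $O$ runs over the $P$-orbits in $\mathbb Z^d$. If $P=I$ and all $\lambda_j\neq0$, the resonances are the numbers $\Lambda(k)$, and*
$$N_T(r)\sim\operatorname{vol}\Big\{\xi\in\mathbb R^d:\sum_j|\langle\xi,\ell_j\rangle|\log\frac1{|\lambda_j|}\le1\Big\}\,|\log r|^d .$$

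For $Q=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we recover the spectra, with algebraic multiplicities, of all three families in [PS]:
$$B_\lambda=S_{(0,1),0}\circ S_{(1,0),\lambda},\qquad T_\lambda=S_{(0,1),\lambda}\circ\mathrm{swap},\qquad T_\lambda\circ T_\mu=S_{(0,1),\lambda}\circ S_{(1,0),\mu}.$$
The integer null vectors of any indefinite $\operatorname{diag}(\pm1,\dots,\pm1)$ span $\mathbb R^d$, so every pair of positive stable and unstable dimensions occurs.

### Method

The proof of Theorem A uses no explicit example. We show that a certain $n$-th derivative, with respect to the map, of the $n$-th Taylor coefficient of $d_G$ is a sum of nonnegative terms. These are indexed by the invariant sets of cardinality $n$ (§6). In §§4–6 we construct an invariant set whose term is large. A Remez inequality then shows that the coefficient itself is almost surely large (§7).

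Several ideas have precedents. Determinants are bounded below by random multiplicative perturbations in [Sj]. The coordinates in §5 are those of Shilnikov and Rugh [R]. The contraction estimate there is in the spirit of [DS]. The proof of Theorem B uses the triangularity idea of [SBJ1, PS], with a quadratic form as degree function.

## 2. Proof of Theorem B

The shear $S_{\ell,\lambda}$ preserves $e_\ell$, so it is invertible. In angular coordinates its derivative is $v\mapsto v+c(\ell\cdot v)Q\ell$, where $c=|b_\lambda'(e_\ell)|>0$. This has determinant $1$, and it increases $v^{\mathsf T}Q^{-1}v$ by $2c(\ell\cdot v)^2$.

Let $p$ be the order of $P$. Since $\hat P\circ S_{\ell,\lambda}\circ\hat P^{-1}=S_{P^{-1}\ell,\lambda}$, the map $T^p$ is a composition of shears involving all the vectors $P^i\ell_j$. If none of these shears increases the form on $v$, then $v$ is unchanged at each step and is orthogonal to every $P^i\ell_j$. Hence $v=0$. A diffeomorphism that strictly increases a nondegenerate quadratic form is Anosov, with unstable dimension equal to the positive index [L]. So $T^p$, and hence $T$, is Anosov.

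For $n\ne0$, the function $b_\lambda(\zeta)^n$ is a power series in $\zeta^{\operatorname{sgn}n}$ with constant term $\lambda^{[n]}$. If $n=\langle k,\ell\rangle$ and $k'=k+j(\operatorname{sgn}n)\ell$, then $\langle k',k'\rangle=\langle k,k\rangle+2j|n|$. Therefore, in $L^2$,
$$e_k\circ T=\Lambda(k)e_{Pk}+\big(\text{modes }k'\text{ with }\langle k',k'\rangle>\langle k,k\rangle\big).$$
It follows that $\int(e_k\circ T^n)\bar e_k$ equals $\prod_{i<n}\Lambda(P^ik)$ if $P^nk=k$, and is zero otherwise. The spanning hypothesis gives $\prod_{i<p}|\Lambda(P^ik)|\le e^{-c|k|}$, so these integrals are summable in $k$. Since the heat kernel is an approximate identity,
$$\sum_{T^nx=x}\frac1{|\det(I-D_xT^n)|}=\lim_{\eta\to0}\sum_ke^{-\eta|k|^2}\int(e_k\circ T^n)\bar e_k=\sum_{\#O\mid n}\#O\Big(\prod_{k\in O}\Lambda(k)\Big)^{n/\#O}.$$
Exponentiating gives the product formula. The asymptotic formula counts lattice points in a dilated convex body. ∎

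## 3. Preliminaries for Theorem A

We use basic hyperbolic theory freely [KH]. Complex neighbourhoods $U$ of $M$ are connected and relatively compact in a complexification, and $\|\cdot\|_U$ is the supremum norm of the holomorphic extension. We write psh for plurisubharmonic. Put
$$\beta_n=n^{1+1/d},\qquad\text{so that } n\log n=o(\beta_n).$$
Fix a small open $C^1$-ball $\mathcal U$ of vector fields about $0$. For $X\in\mathcal U$ the map $G_X$ is Anosov, and structural stability continues the orbits of $F$ to orbits of $G_X$.

We need four standard facts.

**(F1)** We have $\kappa_k\sim ck^{1/d}$, and the span of the $E_k$ is dense in every $C^l$. For each $\delta>0$ there is $U$ with $\|E_k\|_U\le Ce^{\delta\kappa_k}$. For each $U$ there is $\delta>0$ with $|\langle Y,E_k\rangle_{L^2}|\le Ce^{-\delta\kappa_k}\|Y\|_U$. The first bound is analytic elliptic regularity for $e^{\kappa_kt}E_k$ on $M\times(-\delta,\delta)$. The second follows from Cauchy's estimates for $(\nabla^*\nabla)^jY$. The same statements hold for scalar Laplace eigenfunctions.

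**(F2)** Suppose a family of psh functions on a connected complex manifold is uniformly bounded above, and their suprema on a fixed compact set are bounded below. Then the family is relatively compact in $L^1_{\rm loc}$, with psh limits [H, Theorem 3.2.12].

**(F3)** The Lelong number $\mathfrak n(v,z)$ is additive and positively homogeneous in the psh function $v\not\equiv-\infty$. For $\delta>0$, the set $\{z:\mathfrak n(v,z)\ge\delta\}$ is a proper analytic subset [Si].

**(F4)** If $\mathcal Q\subset\mathbb R^m$ is a convex body, $S\subset\mathcal Q$ has positive measure and $\Pi$ is a real polynomial of degree at most $D$, then $\sup_{\mathcal Q}|\Pi|\le(4m|\mathcal Q|/|S|)^D\sup_S|\Pi|$ [BG].

For a smooth weight $W$, define
$$a_n(G,W)=\frac1{n!}\sum_{\pi\in S_n}\operatorname{sgn}\pi\sum_{\substack{\mathbf x\in M^n\\ Gx_i=x_{\pi(i)}\ \forall i}}\frac{\prod_iW(x_i)}{J_\pi(\mathbf x)}.\tag{4}$$
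Here $J_\pi(\mathbf x)$ is the product, over the cycles $c$ of $\pi$, of $|\det(I-D_{x_i}G^{|c|})|$ with any $i\in c$. The exponential formula for permutations gives $d_G(z)=\sum_n(-z)^na_n(G,1)$. We abbreviate $a_n(X)=a_n(G_X,1)$.

**Lemma 1.** *Let $X\in\mathcal U$ be analytic and let $U$ be a complex neighbourhood. There are $\rho,C>0$ such that, for all $n$, the function $Z\mapsto a_n(X+Z)$ extends holomorphically to $\{\|Z\|_U<\rho\}$ and is bounded there by $C^n$. Consequently*
$$|D^na_n(X)[Z_1,\dots,Z_n]|\le(C'n)^n\prod_i\|Z_i\|_U.\tag{5}$$

*Proof.* Let $(x_j)_{j\in\mathbb Z/m}$ be a periodic orbit of $G=G_X$. By hyperbolicity, the operator $(v_j)\mapsto(v_{j+1}-D_{x_j}G\,v_j)$ has an inverse that is bounded in the supremum norm, uniformly over all orbits and all $m$.

In complexified exponential charts along the orbit, $G_{X+Z}$ has the form $v\mapsto D_{x_j}G\,v+R_j(v,Z)$. Here $|R_j(0,Z)|\le C\|Z\|_U$ and $\|\partial_vR_j\|\le C(|v|+\|Z\|_U)$. The contraction principle therefore continues the orbit holomorphically to a ball $\|Z\|_U<\rho$ that does not depend on the orbit. For real $Z$, structural stability shows that this gives all the periodic orbits.

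Along the continued orbit, the linearised operator still has a uniformly bounded inverse. Applying this inverse to sequences supported at one index gives $\|(I-DG_{X+Z}^m)^{-1}\|\le C$. Hence $1/\det(I-DG^m_{X+Z})$ is holomorphic, uniformly bounded, and of constant sign for real $Z$. Since $\#\operatorname{Fix}G^m\le C^m$, formula (4) gives the bound $C^n$. Cauchy's estimates give (5). ∎

## 4. A generic homoclinic orbit

Let $p$ be a periodic point of an analytic Anosov map $G$, let $H=G^{\operatorname{per}(p)}$, and let $o\in W^s(p)\cap W^u(p)\setminus\{p\}$. Call $G$ *nondegenerate* if $p$ and $o$ can be chosen so that:

* no nonzero germ at $p$ of a complex-valued analytic function on $W^s_{\rm loc}(p)$ vanishes at $H^jo$ for all large $j$;
* the same holds for $W^u_{\rm loc}(p)$ and the points $H^{-j}o$.

**Proposition 2.** *Almost surely, $G_{X_\omega}$ is nondegenerate.*

*Proof.* We use the following principle. Let $\mathcal V$ be a convex open set of $C^l$ vector fields. Let $\Theta:\mathcal V\to\mathbb C$ be continuous and not identically zero. Suppose it is real-analytic on each slice $\mathcal V\cap(X+\operatorname{span}(E_1,\dots,E_m))$ with $X$ analytic. Then
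$$\mathbb P\big(X_\omega\in\mathcal V,\ \Theta(X_\omega)=0\big)=0.\tag{6}$$
Indeed, if $X_\omega\in\mathcal V$, then by density $\Theta$ is not identically zero on the $m$-th slice through $X_\omega$ for some $m$. For fixed $m$, this condition on the slice depends only on $(\omega_k)_{k>m}$. It makes the zero set null in the slice, so Fubini's theorem gives (6).

The map $F$ has an infinite basic set, because an attractor contains unstable manifolds. So it has a periodic point $p$ with a homoclinic point $o$, necessarily transverse. Their continuations $p(X),o(X)$ are continuous on $\mathcal U$. They are analytic on slices, by the implicit function theorem and the analytic stable manifold theorem with parameters.

*Step 1: eigenvalues.* Let $\mu=(\mu_1,\dots,\mu_d)$ be the eigenvalues of $D_pH$. For distinct multi-indices $\alpha,\alpha'$, let $\Theta$ be the product of $\mu^\alpha-\mu^{\alpha'}$ over all orderings of the eigenvalues. This is a nonzero polynomial in the entries of $D_pH$. Smooth perturbations supported near $p$ make $D_pH$ fill an open set of matrices, so $\Theta\not\equiv0$ on $\mathcal U$. By (6), almost surely the numbers $\mu^\alpha$, $\alpha\in\mathbb N_0^d$, are pairwise distinct.

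*Step 2: linearising coordinates.* Fix an analytic $X_0$ with this property. Let $\mu_1,\dots,\mu_{d_s}$ be the stable eigenvalues. Choose $\vartheta<1$ and $l\ge2$ with $\vartheta^l<|\mu_i|<\vartheta$ for $i\le d_s$. Let $\mathcal V$ be a small $C^l$-ball about $X_0$, and use a fixed chart translated so that $p(X)=0$.

The eigenvalues are simple and have no resonances of order less than $l$. Hence there are polynomials $\Pi_i$ of degree less than $l$, whose linear parts are eigencovectors, such that $\Pi_i\circ H=\mu_i\Pi_i+O(|z|^l)$. They can be chosen to depend analytically on the jet of $H$ at $p$. On $W^s(p)$ define
$$\varphi_i=\lim_{j\to\infty}\mu_i^{-j}\,\Pi_i\circ H^j\qquad(i\le d_s).$$
Successive terms differ by $O((\vartheta^l/|\mu_i|)^j)$. This estimate is uniform on $\mathcal V$, and locally uniform for complex parameters near a slice. So $\Theta(X)=\prod_i\varphi_i(o(X))$ is continuous, and analytic on slices. For analytic $X$, the $\varphi_i$ are holomorphic coordinates on the complexification of $W^s_{\rm loc}(p)$, and $\varphi_i\circ H=\mu_i\varphi_i$.

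We check that $\Theta\not\equiv0$. For $G=G_{X_0}$, there are points $o'$ arbitrarily close to $o$ in $W^s(p)$ with $\prod_i\varphi_i(o')\ne0$. Fix a closed ball about $o$ containing no other point of the orbit closure of $o$. Take a diffeomorphism $\Psi$ supported in this ball, $C^l$-close to the identity, with $\Psi(o)=o'$. The map $\Psi\circ G$ equals $G$ near the orbit of $p$, and its continued homoclinic orbit is $\dots,G^{-1}o,o',Go',\dots$. For this map, $\Theta=\prod_i\varphi_i(o')\neq0$.

By separability, countably many such balls $\mathcal V$ cover all the fields $X_0$. So (6) shows that almost surely $\varphi_i(o)\ne0$ for all $i\le d_s$.

*Step 3.* Suppose that a germ $f=\sum c_\alpha\varphi^\alpha$ vanishes at $H^jo$ for all $j\ge j_0$, with $j_0$ large. Then
$$0=\sum_{j\ge0}f(H^{j_0+j}o)\,z^j=\sum_\alpha\frac{c_\alpha\,\varphi(H^{j_0}o)^\alpha}{1-z\mu^\alpha}.$$
The last sum is meromorphic on $\mathbb C$, and its terms have distinct poles. Hence every $c_\alpha$ is zero. The same argument for $H^{-1}$ treats $W^u$. ∎

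## 5. Periodic orbits on which a given function is not small

**Proposition 3.** *Let $G$ be nondegenerate and let $U$ be a complex neighbourhood, with a fixed smooth volume. There is $C$ with the following property. If $R\ge2$ and $q$ is holomorphic on $U$ with $\int_U\big|\log|q|\big|\le R$, then $G$ has a periodic orbit $\gamma\subset M$ with*
$$\#\gamma\le C\log R,\qquad\prod_{x\in\gamma}|q(x)|\ge e^{-CR\,\#\gamma}.$$

The proof occupies this section. Replacing $q$ by $\prod_{j<\operatorname{per}(p)}q\circ G^j$ and shrinking $U$, we may assume $G=H$. All constants below are independent of $q$ and $R$.

### 5.1 Passages and excursions

Choose analytic coordinates $z=(x,y)$ at $p$ in which $W^s_{\rm loc}=\{y=0\}$ and $W^u_{\rm loc}=\{x=0\}$. Choose Euclidean norms and $\theta<1$ such that $D_pH=\operatorname{diag}(A_s,A_u)$ with $\|A_s\|,\|A_u^{-1}\|<\theta$. Complexify, and put $|z|=\max(|x|,|y|)$ and $\mathbb B_\rho=\{|z|<\rho\}$.

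After rescaling, $\overline{\mathbb B}_3\subset U$, and on $\mathbb B_3$ the maps $H^{\pm1}$ are holomorphic and $C^1$-close to their linear parts. Let $L\ge1$ be a Lipschitz constant for both. Since the axes are invariant,
$$|x'|\le\theta|x|,\quad|y|\le\theta|y'|\qquad\text{if }(x,y)\in\mathbb B_2\text{ and }H(x,y)=(x',y').\tag{7}$$

Given $t\ge1$ and $z=(x,y)\in\mathbb B_2$, there is a unique orbit segment of $t$ steps in $\mathbb B_2$ that starts with first coordinate $x$ and ends with second coordinate $y$. This follows from the contraction principle, solving forwards for the first coordinate and backwards for the second. We call the segment a *passage*. It is holomorphic in $z$, and real for real $z$. Write its first point as $(x,\eta_t(z))$ and its last point as $(\xi_t(z),y)$. By (7) and Cauchy's estimates, $\xi_t$, $\eta_t$ and their derivatives are $O(\theta^t)$ on $\overline{\mathbb B}_1$.

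For a large $j_0$, let
$$Z^s=\{b:(b,0)=H^jo,\ j\ge j_0\},\qquad Z^u=\{c:(0,c)=H^{-j}o,\ j\ge j_0\},$$
so that $Z^s\times Z^u\subset\mathbb B_{1/4}$. By nondegeneracy, neither set lies in a proper analytic subset of the ball of radius $1/2$ in its factor.

For $i=(b,c)\in Z^s\times Z^u$ there is $n_i\ge1$ with $H^{n_i}(0,c)=(b,0)$. Transversality and the implicit function theorem give a holomorphic map $\chi_i$ near $0$, real on real points, with $\chi_i(0)=(b,c)$ and
$$H^{n_i}(\xi,y)=(x,\eta)\qquad\text{whenever }(x,y)=\chi_i(\xi,\eta).$$

### 5.2 Choice of a probability measure

For a psh function $v\le0$ on $\mathbb B_1$ with $v\not\equiv-\infty$, for $z\in\mathbb B_{1/2}$ and for $0<r<1/2$, put
$$\mathfrak n_r(v,z)=\frac{\sup_{z+\mathbb B_r}v}{\log2r}\ge0.$$
The numerator is convex in $\log r$ and nonpositive. Hence $\mathfrak n_r(v,z)$ decreases to the Lelong number $\mathfrak n(v,z)$ as $r\downarrow0$.

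The function $\mathfrak n_r(\cdot,z)$ is continuous for the $L^1_{\rm loc}$ topology. Indeed, the supremum is an essential supremum, hence lower semicontinuous. It is upper semicontinuous by Hartogs' lemma and continuity in $r$. It follows that $\mathfrak n(\cdot,z)$ is upper semicontinuous.

**Lemma 4.** *For each $\delta>0$ there are $r_0>0$ and a finitely supported product probability $\nu=\nu^s\otimes\nu^u$ on $Z^s\times Z^u$ such that, for all $v$ as above and all $r\le r_0$,*
$$\int\mathfrak n_r(v,z)\,d\nu(z)\le2\delta\,\Big|\sup_{\mathbb B_\theta}v\Big|.$$

*Proof.* If $\sup_{\mathbb B_\theta}v=0$, then $v=0$. Otherwise normalise this supremum to be $-1$. By (F2), $v$ then lies in a fixed compact convex set $\mathcal K=\{v\le0\text{ psh}:\int_{\mathbb B_{1/2}}v\ge-C_0\}$.

We use a minimax principle. Suppose $(g_i)$ are upper semicontinuous concave real functions on $\mathcal K$, and for each $v$ some $g_i(v)<\delta'$. Then some finite convex combination of the $g_i$ is less than $\delta'$ on all of $\mathcal K$. To see this, reduce to finitely many $g_i$ by compactness. Then separate $(\delta',\dots,\delta')$ from the closed convex set $\{(u_i):\exists v\ \forall i,\ u_i\le g_i(v)\}$. The separating functional has nonnegative coefficients.

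For $b\in Z^s$, put $g_b(v)=\inf_{|y|<1/2}\mathfrak n(v,(b,y))$. This is concave and upper semicontinuous. Given $v$, by (F3) the set $\{\mathfrak n(v,\cdot)\ge\delta\}$ meets some slice $\{y=y_0\}$ of $\mathbb B_{1/2}$ in a proper analytic subset. So $g_b(v)<\delta$ for some $b\in Z^s$. The principle gives $\nu^s$ with $\int g_b\,d\nu^s(b)<\delta$ on $\mathcal K$.

Given $v$, the finitely many sets $\{y:\mathfrak n(v,(b,y))\ge g_b(v)+\delta\}$, for $b\in\operatorname{supp}\nu^s$, are proper analytic subsets of $\{|y|<1/2\}$. Some $c\in Z^u$ avoids their union, and then $\int\mathfrak n(v,(b,c))\,d\nu^s(b)<2\delta$. The principle now gives $\nu^u$ with $\int\mathfrak n(v,z)\,d\nu(z)<2\delta$ on $\mathcal K$.

Finally, the open sets $\{v:\int\mathfrak n_r(v,z)\,d\nu(z)<2\delta\}$ increase as $r\downarrow0$ and cover $\mathcal K$. By compactness, one of them equals $\mathcal K$. ∎

Put $K=1+2\log L+|\log\theta|$, and apply Lemma 4 with $\delta=1/(16K)$. Having fixed $\nu$, we choose a large integer $\tau$ and put $r=\theta^{\tau/2}$. In particular, we require $r<\min(r_0,1/8)$.

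### 5.3 Chains

Consider integers $t_j\in[\tau,2\tau]$, points $i_j=(b_j,c_j)\in\operatorname{supp}\nu$, and unknowns $z_j=(x_j,y_j)\in\overline{\mathbb B}_1$. The equation
$$(x_{j+1},y_j)=\chi_{i_j}\big(\xi_{t_j}(z_j),\,\eta_{t_{j+1}}(z_{j+1})\big)\tag{8}$$
ensures that $H^{n_{i_j}}$ sends the last point of the passage $(t_j,z_j)$ to the first point of the passage $(t_{j+1},z_{j+1})$. A solution is therefore an orbit of $H$. Its *$j$-th block* consists of the $t_j+n_{i_j}$ consecutive points beginning with the first point of passage $j$.

For large $\tau$, the right side of (8) is $\frac12$-Lipschitz in the maximum norm and lies within $r$ of $i_j$. Also, all blocks lie in a fixed compact subset of $U$. Thus, given $\zeta=(x_{-k},y_k)\in\overline{\mathbb B}_1$, equations (8) for $-k\le j<k$ have a unique solution, holomorphic in $\zeta$. Call it the *$k$-chain with boundary value $\zeta$*.

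Let $\psi_k(\zeta)$ be the pair $(x_{-k},y_k)$ in the $(k+1)$-chain with boundary value $\zeta$. We write $\psi_k^{t,t'}$ to show the dependence on $t=t_{-k-1}$ and $t'=t_{k+1}$. These maps have three properties.

**(a)** $|\psi_k-(b_{-k-1},c_k)|\le r$. This is immediate from (8).

**(b)** *$\psi_k$ is injective, and $\psi_k(\mathbb B_1)\supset\psi_k(0)+\mathbb B_{e^{-K\tau}}$.*

Suppose $|\psi_k(\zeta)-\psi_k(\zeta')|=u$. By the $\frac12$-Lipschitz property, the two chains satisfy $|z_j-z_j'|\le u$ for $|j|\le k$. Their boundary values are recovered by following the orbit in each direction through one map $H^{\pm n_i}$ and at most $2\tau$ steps in $\mathbb B_2$. Hence $|\zeta-\zeta'|\le C_\nu L^{2\tau}u\le e^{K\tau}u$ for large $\tau$. So $\psi_k$ is injective and open, and it maps $\partial\mathbb B_1$ outside the stated ball. This proves the inclusion.

**(c)** $\psi_k^{t+1,t'+1}(\mathbb B_1)\subset\psi_k^{t,t'}(\mathbb B_\theta)$.

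To see this, delete the first and last points of the orbit and use (7).

### 5.4 Random chains

Let all the $t_j$ and $i_j$ be independent, with $t_j$ uniform on $\{\tau,\dots,2\tau-1\}$ and $i_j$ of law $\nu$. For $k\ge1$, let $q_k(\zeta)$ be the product of $q$ over block $0$ of the $k$-chain with boundary value $\zeta$. Then $q_{k+1}=q_k\circ\psi_k$. Put
$$m_k=\sup_{\mathbb B_1}\log|q_k|,\qquad I_k=m_k-\sup_{\mathbb B_\theta}\log|q_k|\ge0.$$
We claim that
$$\mathbb EI_k\le CR\,2^{-k},\qquad m_k\le CR,\qquad\mathbb Em_k\ge-CR.\tag{9}$$

For $k=1$ there are finitely many choices of data. By (b), each point of block $0$ is an injective holomorphic function of $\zeta$, with values in a compact subset of $U$. The sub-mean-value inequality gives $m_1\le CR$. A change of variables gives $\int_{\mathbb B_\theta}\big|\log|q_1|\big|\le CR$. Hence $|m_1|,I_1\le CR$.

Now condition on the data of the $k$-chain, and put $v=\log|q_k|-m_k$. The point $z^*=(b_{-k-1},c_k)$ is independent of these data. It has law $\nu$, because $\nu$ is a product measure.

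Fix $i_{-k-1}$ and $i_k$ as well, and let $\Phi(t,t')=\sup_{\mathbb B_1}v\circ\psi_k^{t,t'}$. By (b), the monotonicity of $\mathfrak n_r$, and (a),
$$0\le-\Phi(t,t')\le K\tau\,\mathfrak n_{e^{-K\tau}}(v,\psi_k(0))\le K\tau\,\mathfrak n_{2r}(v,\psi_k(0))\le\Gamma:=2K\tau\,\mathfrak n_r(v,z^*).$$
In particular $0\le m_k-m_{k+1}\le\Gamma$. By (c),
$$I_{k+1}\le\Phi(t,t')-\Phi(t+1,t'+1).$$
Summed over $\tau\le t,t'<2\tau$, the right side telescopes along $2\tau-1$ diagonals. So its average is at most $2\Gamma/\tau$.

By Lemma 4, the mean of $\Gamma$ over $z^*$ is at most $4K\tau\delta I_k=\tau I_k/4$. Therefore
$$\mathbb EI_{k+1}\le\tfrac12\mathbb EI_k,\qquad\mathbb E(m_k-m_{k+1})\le\tfrac\tau4\,\mathbb EI_k.$$
This proves (9).

### 5.5 Closing the chain

By Montel's theorem and the maximum principle, there is $\delta_0>0$ such that $I_k\le\delta_0$ implies $|q_k|\ge\frac12e^{m_k}$ on $\mathbb B_{1/2}$.

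Take $k=\lceil C_1\log R\rceil$, and choose independent data as above, indexed by $j\in\mathbb Z/(2k+1)$. The cyclic system (8) has a unique solution. It is real, and all its $z_j$ lie in $\mathbb B_{1/2}$. It therefore gives a closed orbit in $M$ of length between $2k+1$ and $C(2k+1)$.

For each $j$, the window $[j-k,j+k]$ is a $k$-chain with boundary value in $\mathbb B_{1/2}$, and its data have the law of §5.4. Let $m_k^{(j)}$ and $I_k^{(j)}$ be the corresponding quantities. By (9) and Markov's inequality, for large $C_1$ and $C_2$ each of the events
$$\max_jI_k^{(j)}\le\delta_0,\qquad\sum_jm_k^{(j)}\ge-C_2R(2k+1)$$
has probability greater than $1/2$. When both occur, the average of $\log|q|$ along the closed orbit is at least $-CR$. The underlying primitive orbit has the same average. This proves Proposition 3. ∎

## 6. A large derivative of $a_n$

Fix an analytic $X\in\mathcal U$ such that $G=G_X$ is nondegenerate. Constants in this section may depend on $X$.

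Choose a nonconstant analytic function $h:M\to\mathbb R$. Let $V(x)\in T_xM$ be the gradient at $v=0$ of $v\mapsto h\big(F(\exp_x(X(x)+v))\big)$, and put $w=|V|^2$. Both $V$ and $w$ are analytic, and $w\not\equiv0$.

**Lemma 5.** *There are a complex neighbourhood $U$, a constant $C$, and an infinite set $\mathcal S\subset\mathbb N$ with gaps $O(\log n)$, with the following property. For each $n\in\mathcal S$ there are a $G$-invariant set $\{x_1,\dots,x_n\}$ and real functions $f_1,\dots,f_n$ such that*
$$\|f_j\|_U\le e^{Cn^{1/d}},\qquad\det[f_j(x_i)]^2\prod_iw(x_i)\ge e^{-C\beta_n}.$$

*Proof.* Fix an analytic embedding $\iota$ of $M$ in a Euclidean space. Choose $U$ so that $w$ and $\iota$ have bounded holomorphic extensions to $U$, and (F1) holds for scalar eigenfunctions with $\delta=1$. Fix a complex neighbourhood $U_1\Subset U$. We add one periodic orbit at a time, keeping $f_j(x_i)=0$ for $i<j$.

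Suppose $n\ge0$ points have been chosen. There is a real linear combination $q$ of the first $n+1$ scalar eigenfunctions that has $L^2$ norm $1$ and vanishes at these points. We have $\|q\|_U\le e^{C(n+1)^{1/d}}$ and $\sup_M|q|\ge c$. Apply (F2) to the functions $(n+1)^{-1/d}\log|q|$. This gives
$$\int_{U_1}\big|\log|q^2w|\big|\le R:=C(n+1)^{1/d}.$$
Proposition 3 provides an orbit $\{x_{n+1},\dots,x_{n+m}\}$, with $m\le C\log R$, over which the product of $q^2w$ is at least $e^{-CRm}$. Since $q$ does not vanish on it, it is disjoint from the earlier points. Put
$$f_{n+j}(x)=q(x)\prod_{1\le i<j}|\iota(x)-\iota(x_{n+i})|^2\qquad(1\le j\le m).$$
These functions satisfy the required norm bound.

By expansivity, distinct points of an orbit of period $m$ are at least $e^{-Cm}$ apart. Since $m^2=O(R)$,
$$\prod_{j=1}^mf_{n+j}(x_{n+j})^2\,w(x_{n+j})\ge e^{-CRm-Cm^3}\ge e^{-C'm(n+1)^{1/d}}.$$
The matrix $[f_j(x_i)]$ is triangular, so multiplying these bounds proves the lemma. ∎

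For a finite invariant set $\Sigma$, let $J(\Sigma)$ be the product of $|\det(I-DG^{\#\gamma})|$ over the orbits $\gamma\subset\Sigma$. Then $0<J(\Sigma)\le C^{\#\Sigma}$. The next identity removes the signs in (4).

**Lemma 6.** *Let $f_1,\dots,f_n$ be real analytic functions. For $s\in\mathbb R$, put $W_s=e^{s(h-h\circ G)}$ and $Y_{jl}(s)=W_s\,f_j\,(f_l\circ G)\,V$. Then*
$$\mathcal P(s)=\sum_{\pi\in S_n}\operatorname{sgn}\pi\;D^na_n(X)\big[Y_{1\pi(1)}(s),\dots,Y_{n\pi(n)}(s)\big]$$
*is a polynomial of degree at most $n$. Its coefficient of $s^n$ is*
$$\sum_{G\Sigma=\Sigma,\ \#\Sigma=n}\frac{\big(\det[f_j(x)]_{j\le n,\,x\in\Sigma}\big)^2\prod_{x\in\Sigma}w(x)}{J(\Sigma)}.\tag{10}$$

*Proof.* Put $g_l=f_l\circ G$. For a small real matrix $t=(t_{jl})$, put $Z_t=\sum t_{jl}f_jg_lV$ and $G_t=G_{X+Z_t}$. Let $\Omega=\det[\partial/\partial t_{jl}]$ be Cayley's operator, evaluated at $t=0$. Then $\mathcal P(s)=\Omega\,a_n(X+W_sZ_t)$. Write $\Delta_f(\mathbf x)=\det[f_j(x_i)]$, and define $\Delta_g$ in the same way.

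*Step 1: for every smooth real $W$,*
$$\Omega\,a_n(X+WZ_t)=\Omega\,a_n(G_t,W).\tag{11}$$
Let $k_\eta(y,x)=\eta^{-d}\chi(\exp_y^{-1}(x)/\eta)$, where $\chi$ is a smooth radial bump function of integral $1$. We have
$$a_n(G_t,W)=\lim_{\eta\to0}\frac1{n!}\int_{M^n}\det[k_\eta(G_tx_i,x_j)]\prod_iW(x_i)\,d\mathbf x,\tag{12}$$
with convergence of all $t$-derivatives. The same holds for any smooth family of Anosov maps.

To verify (12), expand the determinant. The term indexed by $\pi$ is supported near the finitely many solutions of $G_tx_i=x_{\pi(i)}$. Near such a solution, the vectors $v_i=\exp_{G_tx_i}^{-1}x_{\pi(i)}$, written in orthonormal frames, are coordinates on $M^n$ depending smoothly on $t$. Their Jacobian at the solution is $J_\pi\ne0$. In these coordinates we integrate a fixed mollifier against a smooth function of $(v,t)$, which gives the claim.

For fixed $\mathbf x$, the determinant in (12) depends on $t$ only through the $n$ numbers $u_i=\sum t_{jl}f_j(x_i)g_l(x_i)$. On such functions $\partial/\partial t_{jl}=\sum_if_j(x_i)g_l(x_i)\,\partial_{u_i}$. By multiplicativity of determinants,
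$$\Omega=\Delta_f(\mathbf x)\,\Delta_g(\mathbf x)\,\partial_{u_1}\cdots\partial_{u_n}\big|_{u=0}.$$
Replacing every $f_j$ by $Wf_j$, with the $g_l$ fixed, multiplies this by $\prod_iW(x_i)$. Letting $\eta\to0$ proves (11).

*Step 2.* We evaluate the right side of (11) for $W=W_s$ using (4). Let $\mathbf x(t)$ be the continuation of a solution $\mathbf x$ of $Gx_i=x_{\pi(i)}$. Since $G_t$ permutes the entries of $\mathbf x(t)$, we have $\sum h(x_i(t))=\sum h(G_tx_i(t))$. Hence $\prod_iW_s(x_i(t))=e^{s\Xi(t)}$, where
$$\Xi(t)=\sum_i(h\circ G_t-h\circ G)(x_i(t)).$$
By the definition of $V$,
$$\Xi(0)=0,\qquad\frac{\partial\Xi}{\partial t_{jl}}(0)=\sum_if_j(x_i)\,w(x_i)\,g_l(x_i).$$
The operator $\Omega$ is homogeneous of order $n$. So $\Omega(e^{s\Xi}/J_\pi)$ is a polynomial in $s$ of degree at most $n$, and its coefficient of $s^n$ is
$$\frac{\det[\partial\Xi/\partial t_{jl}(0)]}{J_\pi(\mathbf x)}=\frac{\Delta_f(\mathbf x)\,\Delta_g(\mathbf x)\prod_iw(x_i)}{J_\pi(\mathbf x)}.$$
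Now $g_l(x_i)=f_l(x_{\pi(i)})$, so $\Delta_g=\operatorname{sgn}\pi\cdot\Delta_f$. This cancels the sign in (4). Tuples with a repeated entry contribute zero, and each invariant set of cardinality $n$ arises from exactly $n!$ pairs $(\pi,\mathbf x)$. This gives (10). ∎

**Proposition 7.** *There is $A$ such that for every $n\in\mathcal S$ there are indices $k_1,\dots,k_n$ with*
$$\sum_i\kappa_{k_i}\le A\beta_n,\qquad|D^na_n(X)[E_{k_1},\dots,E_{k_n}]|\ge e^{-A\beta_n}.$$

*Proof.* Use the functions of Lemma 5 in Lemma 6. All terms of (10) are nonnegative, so the sum is at least $e^{-C\beta_n}$. By Chebyshev's bound for leading coefficients, $|\mathcal P(s)|\ge2^{-n}e^{-C\beta_n}$ for some $s\in[-1,1]$.

On a fixed complex neighbourhood $U_2$, the fields $Y_{jl}(s)$ have norm at most $e^{Cn^{1/d}}$. Take the largest of the $n!$ terms of $\mathcal P(s)$ and normalise. We obtain real fields $Y_i$ with
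$$\|Y_i\|_{U_2}\le1,\qquad|D^na_n(X)[Y_1,\dots,Y_n]|\ge e^{-C_1\beta_n}.$$

By (F1), $Y_i=\sum_kc_{ik}E_k$ with $|c_{ik}|\le Ce^{-3\delta\kappa_k}$ for some $\delta>0$. Also $\|E_k\|_{U_3}\le Ce^{\delta\kappa_k}$ for some $U_3$. Expand multilinearly. By (5) on $U_3$, the terms with $\sum\kappa_{k_i}>A\beta_n$ contribute at most $(Cn)^ne^{-\delta A\beta_n}$. For large $A$, this is less than $\frac12e^{-C_1\beta_n}$. The coefficients $\prod_ic_{ik_i}$ of the remaining terms have absolute sum at most $C^n$. So one of these terms gives the claim, after increasing $A$. ∎

## 7. Proof of Theorem A

By (F1), $\sum_ke^{-\sigma\kappa_k}\|E_k\|_{U_0}<\infty$ for some $U_0$. Apply Lemma 1 at $X=0$. For small $\varepsilon$, every $X_\omega$ lies in $\mathcal U$, and $A_n(\omega)=a_n(X_\omega)$ extends holomorphically to $\{\sup_k|\omega_k|<3\}$ with $|A_n|\le C^n$.

For an integer $B\ge1$, let $\mathcal E_{n,B}$ be the event that some partial derivative of $A_n$ of order $n$, in the first $m=n^{d+2}$ variables, has modulus at least $e^{-B\beta_n}$ at $\omega$.

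**Lemma 8.** *For fixed $B$ and large $n$,*
$$\mathbb P\big(\mathcal E_{n,B}\cap\{|A_n|<e^{-(B+2)\beta_n}\}\big)\le n^{-2}.$$

*Proof.* Fix $(\omega_k)_{k>m}$. Partition $[-1,1]^m$ into equal cubes of side $\rho$, where $\frac12e^{-n^{1/d}}\le\rho\le e^{-n^{1/d}}$. Let $\mathcal Q$ be a cube containing a point $\omega^*$ of $\mathcal E_{n,B}$, and put $S=\mathcal Q\cap\{|A_n|<e^{-(B+2)\beta_n}\}$. It suffices to show $|S|\le n^{-2}|\mathcal Q|$.

Let $\Pi$ be the Taylor polynomial of $A_n$ at $\omega^*$ of degree $D=(B+3)n$. For large $n$, Cauchy's estimates on complex lines through $\omega^*$ give
$$\sup_{\mathcal Q}|A_n-\Pi|\le C^n\rho^D\le e^{-(B+2)\beta_n}.$$
Markov's inequality for derivatives of polynomials, applied $n$ times, gives
$$\sup_{\mathcal Q}|\Pi|\ge\Big(\frac\rho{2D^2}\Big)^ne^{-B\beta_n}\ge(4D^2)^{-n}e^{-(B+1)\beta_n}.$$
If $|S|>n^{-2}|\mathcal Q|$, then (F4) gives
$$\sup_{\mathcal Q}|\Pi|\le2(4mn^2)^De^{-(B+2)\beta_n}.$$
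The last two bounds imply $\beta_n=O(n\log n)$, which is false for large $n$. ∎

By Proposition 2, Proposition 7 applies almost surely at $X=X_\omega$. Its indices satisfy $k_i=O(n^{d+1})$ by (F1). Passing to derivatives in $\omega$ multiplies its lower bound by $\varepsilon^ne^{-\sigma\sum\kappa_{k_i}}\ge e^{-C\beta_n}$. So, almost surely, there is $B$ such that $\mathcal E_{n,B}$ occurs for all large $n\in\mathcal S$.

Apply Lemma 8 and the Borel–Cantelli lemma over all $n\in\mathbb N$, for each integer $B$. We conclude that almost surely there is $C_*$ with
$$|a_n(G,1)|\ge e^{-C_*n^{1+1/d}}\qquad\text{for all large }n\in\mathcal S.\tag{13}$$

Fix such a $G$, and let $(\rho_j)$ be its nonzero resonances. By (1), $d_G$ has order zero, so $d_G(z)=\prod_j(1-\rho_jz)$. The gaps of $\mathcal S$ are $O(\log n)$. Hence for every large $t$ there is $n\in\mathcal S$ with $\frac12(t/2C_*)^d\le n\le(t/2C_*)^d$. Cauchy's inequality and (13) give
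$$\log\max_{|z|=e^t}|d_G(z)|\ge nt-C_*n^{1+1/d}\ge\frac{nt}2\ge ct^{d+1}.$$
By the product formula and (1), the left side is at most
$$\sum_j\log(1+e^t|\rho_j|)\le(t+C)N_G(e^{-t})+\sum_{k\ge0}e^{-k}N_G(e^{-t-k-1})\le(t+C)N_G(e^{-t})+Ct^d.$$
Therefore $N_G(e^{-t})\ge c't^d$ for all large $t$. Together with (1), this proves (3). Letting $\varepsilon\to0$ gives the density statement. ∎

*Proof of the Corollary.* For $j\ge3$, let $\mathcal O_j$ be the set of smooth Anosov diffeomorphisms that, for some $r<1/j$, have more than $|\log r|^{d-1/j}$ resonances of modulus greater than $r$. This set is open, because nonzero resonances, counted with multiplicity, vary continuously in the $C^\infty$ topology [GL, Theorem 2.7]. It is dense by Theorem A, because analytic diffeomorphisms are $C^\infty$-dense. Every map in $\bigcap_j\mathcal O_j$ has the stated property. ∎
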